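# Higher property (T) for mapping class groups and automorphism groups of free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, in a fixed degree and for large $g$, the cohomology of the moduli space $\mathcal M_g^n$ with coefficients in a unitary local system comes from the invariant vectors. The local system may have infinite rank, and the bound on $g$ does not depend on it. In other words, pure mapping class groups of large genus have the higher Kazhdan property $(T_k)$. We prove the same for $\operatorname{Aut}(F_n)$ and $\operatorname{Out}(F_n)$. Consequences include a uniform spectral gap for Hodge Laplacians on all covers, Frobenius stability, and stable rational acyclicity of every finite index subgroup of $\operatorname{Aut}(F_n)$.

## 1 Introduction

**Notation:** We write $\Sigma_{g,r}$ for the compact oriented surface with genus $g$ and $r$ boundary circles. Its mapping class group relative to the boundary and to $n$ labeled points is $\operatorname{PMod}^n_{g,r}$, and in $\operatorname{Mod}^n_{g,r}$ the points may be permuted. Zero indices are dropped. Thus $\operatorname{PMod}_g^n$ is the orbifold fundamental group of $\mathcal M_g^n$. Hilbert spaces are complex and of arbitrary dimension.

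Following Bader–Sauer [BS], a group $G$ has *property* $(T_k)$ if $H^i(G;V)=0$ for all $i\le k$ and all unitary representations $V$ with $V^G=0$. Property $(T_1)$ is Kazhdan's property (T).

### Stability and unitary coefficients

Harer [H1] proved that $H^i(\operatorname{PMod}_g^n;\mathbb Q)$ stabilizes as $g$ grows. Jiménez Rolland [JR] proved that, as $n$ grows, it is representation stable in the sense of Church–Farb [CF]. Her theorem controls the cohomology of $\operatorname{Mod}_g^n$ with coefficients that factor through $S_n$. Putman [P1] treated coefficients that factor through the action on mod $\ell$ homology, by showing that level $\ell$ subgroups have no new stable rational cohomology.

Much more is known for arithmetic groups. Extending work of Borel [Bo] and Garland [Gar], Bader–Sauer proved that lattices in simple Lie groups of real rank $d$ have $(T_{d-1})$. In degree one, Kaluba–Kielak–Nowak [KKN] proved property (T) for $\operatorname{Aut}(F_n)$ with $n\geq 6$. Nowak [N] proved it for quotients of $\operatorname{Mod}_g$, $g\ge3$, in which the Torelli group has nilpotent image.

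### Main result

**Theorem 1.1.** *For all $k,r,n\ge0$ there is $g_0$ such that $\operatorname{PMod}^n_{g,r}$ has property $(T_k)$ for $g\ge g_0$.*

Permutation representations show that Putman's conclusion holds for all finite index subgroups, in a range independent of the subgroup. The next two corollaries need infinite dimensional coefficients.

**Corollary 1.2 (Uniform spectral gap).** *Let $g\ge g_0$, and let $X$ be a classifying space for $\operatorname{PMod}^n_{g,r}$ with finite skeleta. There is $\varepsilon>0$ such that, on every connected cover of $X$, the Hodge Laplacian on $\ell^2$-cochains of degree $i\le k$ has no spectrum in $(0,\varepsilon)$. Its kernel is $H^i(X;\mathbb C)$ for finite covers and zero for infinite covers.*

A group $G$ is *Frobenius stable* if any maps $\phi_j\colon G\to U(d_j)$ with $\|\phi_j(ab)-\phi_j(a)\phi_j(b)\|\to0$ for all $a,b$ are pointwise asymptotic to homomorphisms. Here the norm is the unnormalized Hilbert–Schmidt norm.

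**Corollary 1.3.** *For large $g$, the group $\operatorname{Mod}_g$ is Frobenius stable.*

**Remark:** Our proof uses compactness and gives no explicit $g_0$. The points must be labeled, because $H^2(\operatorname{PMod}_g^n;\mathbb Q)$ contains the standard representation of $S_n$ [JR, Section 3]. For large $g$, the case $k=1$ is incompatible with the claim of the preprint [A].

### Puncture stability for covers

Combining Theorem 1.1 with the method of [JR] removes the dependence on $n$ for covers pulled back from $\mathcal M_g$.

**Corollary 1.4.** *Fix $i$ and let $g$ be large. Let $\Gamma<\operatorname{Mod}_g$ have finite index, with preimage $\Gamma^n<\operatorname{PMod}_g^n$. Then $H^i(\operatorname{PMod}_g^n;\mathbb Q)\to H^i(\Gamma^n;\mathbb Q)$ is an isomorphism of $S_n$-representations for every $n$.*

### Automorphism groups of free groups

Up to a finite kernel, the mapping class group of $\#^n(S^1\times S^2)$ is $\operatorname{Out}(F_n)$. Our method applies here as well.

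**Theorem 1.5.** *Fix $k$ and let $n$ be large. If $G$ is a finite index subgroup of $\operatorname{Aut}(F_n)$ or $\operatorname{Out}(F_n)$, then $H^i(G;V)=0$ for $1\le i\le k$ and every unitary representation $V$. In particular $H^i(G;\mathbb Q)=0$ in these degrees.*

This extends Galatius's vanishing theorem [Gal] to all finite index subgroups, in a range independent of the subgroup. The case of level $\ell$ subgroups is conjectured in [P1].

### Outline of the proof of Theorem 1.1

For a surface $Y$, let $G(Y)$ be its mapping class group and $P_Y$ the orthogonal projection onto the $G(Y)$-invariant vectors. Write $\natural$ for boundary connected sum. The central estimate is the following.

**Theorem 1.6 (Near independence).** *For each $c$ there is $C$ such that the following hold in every unitary representation.*

1. *Let $Y=\Sigma_{g,r}$ with $1\le r\le c$. Let $\mathbf a,\mathbf b$ be disjoint systems of at most $c$ arcs, with $Y\setminus(\mathbf a\cup\mathbf b)$ connected. Then $\|P_{Y\setminus\mathbf a}P_{Y\setminus\mathbf b}-P_Y\|\le Cg^{-3}$.*
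2. *Let $Y',Y''$ have at most $c$ boundary components and be attached to $Y=\Sigma_{g,1}$ along disjoint intervals. Then $\|P_{Y'\natural Y}P_{Y\natural Y''}-P_{Y'\natural Y\natural Y''}\|\le C/g$.*

Section 3 uses Kähler geometry in genus zero to obtain two estimates with polynomial loss. Section 4 constructs averages that gain an arbitrary power of the genus. Together they give property (T) in Section 5 and Theorem 1.6 in Section 6.

In Section 7 we induct on the degree. Near independence lets us represent a class by a cocycle whose values are supported away from certain subsurfaces. We then place a test subsurface transversally to these supports, which forces the class to vanish on it. Section 8 treats free groups.

Several ideas are borrowed. Hodge theory was applied to quotients of the curve complex by Boggi (see [P2]), and Hodge index inequalities are related to expansion in [ALOV]. Our averages are modeled on de Finetti arguments for braid groups [GK]. The use of ultraproducts in higher degrees follows [BS].

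## 2 Preliminaries

### 2.1 Surfaces

Unless stated otherwise, surfaces are compact, connected and oriented, with nonempty boundary. We use the following facts; see [FM, W].

- The group $G(Y)$ has type $F_\infty$, and it is perfect in genus at least $3$.
- Two embeddings of a ribbon graph in $Y$ that agree near $\partial Y$ and have connected complements differ by an element of $G(Y)$.
- An inclusion of surfaces of large genus induces an isomorphism on the cohomology of mapping class groups in a fixed degree.
- Fix $p,q\in\partial Y$. The systems of arcs from $p$ to $q$ with connected complement, ordered at the two ends as parallel arcs would be, form a semi-simplicial set $O(Y)$. It is $(g-2)$-connected, where $g$ is the genus of $Y$. The group $G(Y)$ is transitive on simplices of each dimension, with stabilizers $G(Y\setminus\mathbf a)$.

**Lemma 2.1.** *Let $\mathbf a,\mathbf b$ be disjoint arc systems such that $Y\setminus(\mathbf a\cup\mathbf b)$ is connected of genus at least $2$. Then $G(Y\setminus\mathbf a)$ and $G(Y\setminus\mathbf b)$ generate $G(Y)$.*

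*Proof.* By induction it suffices to treat single arcs $a,b$. Choose $\phi\in G(Y\setminus b)$ such that $(a,\phi a)$ is an edge of $O(Y)$. Since $O(Y)$ is connected with one orbit of edges, $\phi$ and the stabilizer of $a$ generate $G(Y)$. ∎

### 2.2 Affine actions

Let $G$ act isometrically on an affine Hilbert space $A$ with linear part $V$. For a subgroup $H$ with a fixed finite generating set, put
$$|A|_H=\inf_{x\in A}\Big(\sum_s\|sx-x\|^2\Big)^{1/2}.$$
This is the norm of the component $(b(s))_s$ of $(sx-x)_s$ orthogonal to all coboundaries. That component is independent of $x$, so each $b(s)$ is fixed by the centralizer of $H$. By Shalom [S], a finitely generated group $G$ has (T) if $|A|_G=0$ for every $A$.

For $x\in A$ and $z\in V$, the function $\chi(\phi)=\langle\phi x-x,z\rangle$ satisfies
$$\chi(\phi\psi)-\chi(\phi)-\chi(\psi)=\langle\psi x-x,\phi^{-1}z-z\rangle.\tag{1}$$

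For an isometry $\tau$, define
$$q_\tau(x)^2=\sum_{j\ge1}j^{-2}\|\tau^jx-x\|^2.$$
The function $q_\tau$ is convex. We have $q_{\tau\tau'}\le q_\tau+q_{\tau'}$ for commuting isometries, and $q_\tau(x)\le C_e(q_{\tau^e}(x)+\|\tau x-x\|)$. The next lemma is a quantitative form of an argument of Bridson [Br].

**Lemma 2.2.** *Suppose $\tau=\prod_{i=1}^l[a_i,b_i]$ commutes with all $a_i,b_i$. Then*
$$q_\tau(x)^2\le C_l\sum_i\big(\|a_ix-x\|^2+\|b_ix-x\|^2\big).$$

*Proof.* Split $A$ according to the spectrum $e^{i\theta}$ of the linear part of $\tau$, using $\{\theta=0\}$ and dyadic intervals of each sign. The $a_i,b_i$ preserve this splitting and both sides are additive, so we may treat one factor at a time.

If $\theta=0$, then $\tau$ translates by a vector $z$ fixed by all $a_i,b_i$. By (1), $\chi$ is a homomorphism on the group they generate, so $\|z\|^2=\chi(\tau)=0$.

If $|\theta|\asymp\varepsilon$, then $\tau$ has a unique fixed point $o$, which all $a_i,b_i$ fix. Take $z=x-o$. Then $q_\tau(x)^2\le C\varepsilon\|z\|^2\le C'|\chi(\tau)|$. Applying (1) to the product of commutators gives the required bound on $|\chi(\tau)|$. ∎

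### 2.3 Triple covers

Let $\Gamma_N$ be the mapping class group of the Riemann sphere with unordered marked points $1,\dots,N$. It is generated by the half twists $\sigma_i$.

Let $\Sigma=\Sigma_{g,r}$ with $g\geq3$, and let $Z$ be the group generated by its boundary twists. Then $G(\Sigma)/Z$ is the pure mapping class group of a closed surface $\bar\Sigma$ with $r$ marked points. Put $N=2g+4+r$. Let $\mathcal H$ be the set of simple threefold branched covers $\pi\colon\bar\Sigma\to S^2$ whose branch values and images of marked points are exactly $1,\dots,N$, up to isotopy of $\bar\Sigma$ relative to the marked points.

The group $G(\Sigma)/Z$ acts freely on $\mathcal H$ with finite quotient. Using rays in the lower half plane, an orbit is recorded by a *coloring*, up to relabeling the sheets. A coloring assigns to each of $1,\dots,N$ either a transposition, or a marked point and a sheet. The transpositions generate $S_3$ and have product $1$.

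The group $\Gamma_N$ acts by postcomposition, and this action is transitive. Without marked points, this combines the Lüroth–Clebsch uniqueness theorem with the theorem that every mapping class is a lift [BE]. The marked points cause no difficulty, since a generic motion of them keeps their images distinct and away from the branch values.

We also use the theorem of Montesinos–Morton [MM]: for a simple threefold cover of a disc by a surface with connected boundary, every mapping class is the lift of a braid. It extends to marked points in the same way.

If $G(\Sigma)/Z$ acts on $A$, let $\hat A$ be the space of equivariant maps $\mathcal H\to A$, with the mean square metric over the finite quotient. It carries an action of $\Gamma_N$. For a unitary representation $V$, the invariant vectors of $\hat V$ are the constant maps with value in $V^{G(\Sigma)}$.

## 3 Two estimates in genus zero

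The complement of a normal crossing divisor in a compact Kähler manifold $(\bar X,\omega_0)$ carries complete Kähler metrics $\omega_0+\varepsilon\omega_1$ of Poincaré type and finite volume. On a complete Kähler manifold, an $L^2$ harmonic form with values in a flat unitary bundle is closed and coclosed, as are its $(p,q)$-components. The usual proofs [D] do not depend on the rank of the bundle. All our choices are $S_N$-invariant, and $N\ge6$.

### 3.1 Affine actions of $\Gamma_N$

A *lantern* is a four-holed sphere in $S^2\setminus\{1,\dots,N\}$, each of whose complementary discs contains a marked point, together with the seven curves of a lantern relation.

**Proposition 3.1.** *Let $\Gamma_N$ act on $A$. Suppose that every lantern admits a point $x$ with $q_\tau(x)\le\nu$ for its seven twists. Then*
$$\inf_x\max_i\|\sigma_ix-x\|\le C\sqrt N\,\nu,$$
*where $C$ is absolute.*

*Proof.* **Step 1: a map of finite energy.** For $y\ge1$ choose smooth weights $w(u,y)\ge0$, supported in $|u|\le y$, with $\sum_jw(u-j,y)=1$, $w\le C/y$ and $|\nabla w|\le C/y^2$. The map $f_x(u+iy)=\sum_jw(u-j,y)\tau^jx$ is $\tau$-equivariant. For $0\le u\le1$,
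$$\|f_x-x\|^2+y^2\|\nabla f_x\|^2\le\frac Cy\sum_{1\le j\le2y}\|\tau^jx-x\|^2.\tag{2}$$
The right side is at most $Cy\,q_\tau(x)^2$, and its integral against $dy/y^2$ is at most $Cq_\tau(x)^2$.

Every twist has finite $q$ at one point, hence at all points. In each boundary chart of $\overline{\mathcal M}{}_0^N$, use products of these weights for the commuting twists. By (2), the resulting local maps have finite energy, and their differences on overlaps are square integrable. A partition of unity, followed by averaging over $S_N$, gives a $\Gamma_N$-equivariant map $f$ from Teichmüller space to $A$, of finite energy on $\mathcal M_0^N$.

**Step 2: the harmonic form.** Let $\alpha=\lim d(f-u_j)$ be the $L^2$ harmonic part of $df$, with $u_j$ compactly supported. Its components of types $(1,0)$ and $(0,1)$ are closed. Hence
$$\Omega=i\langle\alpha^{1,0}\wedge\alpha^{1,0}\rangle-i\langle\alpha^{0,1}\wedge\alpha^{0,1}\rangle$$
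is a closed positive form of finite mass. By the Skoda–El Mir theorem [D], its extension by zero is a closed current. Its pushforward to $\overline{\mathcal M}{}_0^{N-1}$ is closed of degree zero, so it is constant. Thus $\alpha$ has the same energy $E$ on almost every fiber of a forgetful map. By Fatou's lemma it has energy at most $E$ on every fiber.

**Step 3: $E\le CN\nu^2$.** On almost every fiber, $\alpha$ is harmonic and is an $L^2$ limit of a subsequence of the forms $d(f-u_j)$. On a punctured compact curve, any section of finite energy can be approximated in energy by compactly supported sections: truncate its norm and use logarithmic cutoffs. Therefore $E$ is at most the energy of any equivariant map on such a fiber.

Take a fiber made of $N-3$ pairs of pants of bounded geometry, joined by necks of length $\ell$. Removing the moving point from a pair of pants gives a lantern. The three boundary loops act as quotients of commuting twists of that lantern. So there is a point $x$ at which all three have $q\le2\nu$. Its orbit gives a map of energy at most $C\nu^2$ on the pants, which we continue along each end by $f_x$.

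On a neck, interpolate linearly between the maps $f_x$ and $f_{x'}$ coming from its two ends. By (2), this costs at most $C(\nu^2+\|x-x'\|^2/\ell)$. For large $\ell$ we obtain the asserted bound on an open set of fibers.

**Step 4: displacements.** Pull $\alpha$ back to configurations $(z_1,\dots,z_N)$ in $\mathbb C$. Where mutual distances are at least $1/2$, the mean value inequality on fibers bounds the coefficients of $dz_i$ and $d\bar z_i$ by $C\sqrt E$. A half twist moves two points a bounded distance within this region.

Let $x_j$ be the average of $f-u_j$ over a small neighborhood of a lift of the configuration $(1,\dots,N)$. By local $L^2$ convergence, $\sigma_ix_j-x_j$ tends to an average of integrals of $\alpha$ along half twists. Its limit therefore has norm at most $C\sqrt E$. ∎

### 3.2 Unitary representations of $\Gamma_N$

Let $c_i$ be the round curve enclosing $i$ and $i+1$.

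**Lemma 3.2.** *Let $V^{\Gamma_N}=0$ and $w\in V$. For some $i$, the projection of $w$ to $V^{\operatorname{Stab}(c_i)}$ has squared norm at most $6\|w\|^2/N$.*

*Proof.* A vector $u\in V^{\operatorname{Stab}(c_1)}$ determines vectors $u_c$ for all curves $c$ enclosing two points. For disjoint such curves, write $\langle u_c,u_{c'}\rangle=\langle Qu,u\rangle$. Here $Q$ is a self-adjoint contraction independent of the pair.

Let $\bar X$ be the Fulton–MacPherson compactification [FMa] of the space of $N$ distinct ordered points on $\mathbb P^1$, with boundary divisors $D_J$. Represent $D_{ij}$ by a smooth closed real $(1,1)$-form $\eta_{ij}$ supported close to it. On that support there is a distinguished short curve $c$, so $u_c$ is a parallel section. Put $\eta=\sum u_c\eta_{ij}$.

For a Poincaré metric $\omega$ and a $V$-valued $(1,1)$-form $\xi$, the form $\langle\xi\wedge\xi\rangle\wedge\omega^{N-2}$ is a positive multiple of $(|\Lambda\xi|^2-|\xi|^2)\omega^N$. There are no nonzero $S_N$-equivariant $L^2$ harmonic sections, since they would be parallel. Hence, for $\xi=\eta+i\partial\bar\partial f$ with $f$ compactly supported, we can make $\|\Lambda\xi\|_{L^2}$ arbitrarily small. Stokes' theorem gives
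$$\int\langle\eta\wedge\eta\rangle\wedge\omega^{N-2}\le0.$$
The form $\langle\eta\wedge\eta\rangle$ is smooth on $\bar X$. Passing to limits, we may replace $\omega$ by the nef class $\lambda=\sum\lambda_i$, where $\lambda_i$ is the point class of the $i$th factor.

The diagonal class $\lambda_i+\lambda_j$ pulls back to $\sum_{J\supset\{i,j\}}D_J$. Intersect with $\lambda^{N-2}/(N-2)!$. For distinct indices, the products $D_{ij}D_{kl}$, $D_{ij}D_{ijk}$ and $D_{ij}(\lambda_i+\lambda_j)$ give $4$, $3$ and $2$. The products $D_{ij}D_J$ with $J\supset\{i,j\}$ and $|J|>3$ give $0$. So $D_{ij}^2$ gives $8-3N$, and the inequality reads
$$Q\le\frac{3N-8}{2(N-2)(N-3)}\le\frac3N.$$

Now take the $n=\lfloor N/2\rfloor$ curves $c_1,c_3,\dots$. The Gram operator of their invariant subspaces is a direct sum of copies of $1+(n-1)Q$ and $1-Q$. So the sum of the $n$ projections has norm at most $5/2$. Finally, $5/(2n)\le6/N$. ∎

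A *frame* is obtained by dividing $\{1,\dots,N\}$ into intervals and removing from $S^2$ a round disc about each interval with more than one point.

**Proposition 3.3.** *Suppose $x\in V$ is moved by at most $\delta$ by each $\sigma_i$, and by each pure mapping class supported in a frame with at most $12$ intervals. Then $\operatorname{dist}(x,V^{\Gamma_N})\le CN^6\delta$.*

*Proof.* An ordered forest $\mathbf f$ of $n$ planar binary trees with $N$ leaves in total determines a round multicurve, with one circle for each internal vertex. Let $K_{\mathbf f}$ be the group generated by its twists, and let $G_{\mathbf f}$ be its pure stabilizer. Put $d_n=\max_{\mathbf f}\operatorname{dist}(x,V^{G_{\mathbf f}})$. The distance to the invariants is at most the largest displacement, so $d_{12}\le(N+1)\delta$.

Fix $\mathbf f$ with $n>12$ trees, and give $\bigoplus_{\pi\in S_n}V$ the mean square norm. Cabled braids act on this space, rearranging the trees. On the subspace $U=\bigoplus_\pi V^{K_{\pi\mathbf f}}$ the action factors through $\Gamma_n$. Any rearrangement is realized by a word of length at most $N^2$. Let $\mathbf x=(x,\dots,x)$.

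In each orbit of $\operatorname{Stab}(c_i)<\Gamma_n$ on $S_n$, choose one $\pi$. Join the trees in positions $i,i+1$ of $\pi\mathbf f$ to get a forest $\mathbf f'$. Project $x$ to $V^{G_{\mathbf f'}}$ and extend equivariantly over the orbit. This shows that
$$\operatorname{dist}(\mathbf x,U^{\operatorname{Stab}(c_i)})\le d_{n-1}+N^2\delta\quad\text{for every }i.$$
By Lemma 3.2, $\operatorname{dist}(\mathbf x,U^{\Gamma_n})$ is at most $(1-6/n)^{-1/2}$ times this bound. Some component of an invariant vector is that close to $x$, and we transport it to the component indexed by $\mathbf f$. Thus
$$d_n\le(1-6/n)^{-1/2}(d_{n-1}+2N^2\delta).$$
The product of these factors is $O(N^3)$, so $d_N\le CN^6\delta$. Passing from the pure group to $\Gamma_N$ costs at most another $d_N+N^2\delta$. ∎

## 4 Averaging over grids

Fix positive integers $t,m$, and put
$$M=tm,\qquad D=2^{t+1}t!\,m^{-t/2}.$$
Let $Y$ have genus at least $5M$. Let $(y_\beta)$ be a $G(Y)$-equivariant family of unit vectors, indexed by the nonseparating arcs from $p$ to $q$.

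Consider the planar graph from $p$ to $q$ made of $s$ bundles of $m$ parallel edges, joined in series by single edges. An *$s$-grid* is an embedding $e$ of this ribbon graph with connected complement. Let $\bar y(e)$ be the average of $y_\beta$ over its $m^s$ monotone paths. Two grids form a *pair* if they meet only at $p,q$, the first lies to the left at both ends, and their union has connected complement.

**Lemma 4.1.** *For a pair of $t$-grids, $\|\bar y(e)-\bar y(e')\|\le D$.*

*Proof.* Pairs of $s$-grids form one orbit, so the distance is a number $D_s$, with $D_0\le2$. Embed, with connected complement, a chain of $s+1$ bundles of $2m$ edges. Choosing the left or right half of each bundle gives an $(s+1)$-grid. We estimate the effect of changing one choice.

Keeping only edge $j$ of that bundle gives an $s$-grid $e_j$. All $(e_i,e_j)$ with $i<j$ are equivalent under $G(Y)$, so the vectors $\bar y(e_j)$ form a regular simplex. Its side is at most $2D_s$, because some third grid forms a pair with both $e_i$ and $e_j$. The barycenters of its two halves are therefore within $2D_s/\sqrt m$.

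After the common edges are pushed apart, the all-left and all-right grids form a pair. Hence $D_{s+1}\le2(s+1)D_s/\sqrt m$. ∎

We now realize these averages in the group algebra. A *reservoir* for a subsurface $T\subset Y$ is a boundary connected sum of $M$ handles, attached to $T$ along an interval. A *lasso* $\gamma$ is a simple closed curve in $T$ joined by an arc to that interval.

For each handle of the reservoir, consider the handle slide that drags one of its feet around the lasso. If an arc $\beta$ crosses the curve once and misses the rest of the lasso, the slide replaces $\beta$ by its band sum with that foot. Composing slides in the order of the handles produces parallel band sums with any chosen set of feet.

Divide the handles into $t$ consecutive groups of $m$. Let $\Pi_\gamma$ be the average of these composites over the $m^t$ sets that meet each group in a nonempty initial segment. The resulting arcs are the paths of a $t$-grid. Its complement is connected, because the region between adjacent edges of a bundle contains exactly one foot of a handle. So $\Pi_\gamma y_\beta$ is a grid average. Disjoint lassos with distinct reservoirs give commuting operators.

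Let $\boldsymbol\beta=(\beta_1,\dots,\beta_l)$ be an arc system of $Y$ lying in $T$. A *dual system* consists of disjoint lassos $\gamma_i$ with distinct reservoirs, such that $\gamma_i$ crosses $\beta_i$ once, as above, and misses the other arcs. We require the complement in $T$ of the arcs and lassos to be connected of genus at least $3l+2$.

**Corollary 4.2.** *Let $v$ be a unit vector fixed by $G(Y\setminus\boldsymbol\beta)$, and put $z=\prod_i\Pi_{\gamma_i}v$. Suppose that $T$ has $l$ further reservoirs and that $Y$ has genus at least $5M+l$. Then $z$ is within $lD$ of a vector $z'$ constructed in the same way from the further reservoirs, and*
$$\|\phi z-z\|\le C_\phi D\qquad(\phi\in G(T)).$$
*The constant depends only on $\phi$ and the configuration in $T$. If $G(T)$ has (T), it can be chosen independently of $\phi$.*

*Proof.* Choose a second configuration $(\boldsymbol\beta',\boldsymbol\gamma')$ in $T$, disjoint from the first and with connected joint complement. Its arcs have the same endpoints and lie to the right of the old ones. Transport $v$ to it to define $z'$. Replace one arc and its lasso at a time, applying Lemma 4.1 in $Y$ cut along the other arcs. This gives $\|z-z'\|\le lD$.

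The subgroup of $G(T)$ supported off the first configuration fixes $z$, and the one supported off the second fixes $z'$. Elements of either subgroup therefore move $z$ by at most $2lD$. These subgroups generate $G(T)$ by Lemma 2.1. ∎

## 5 The first cohomology

**Theorem 5.1.** *There is $g_1$ such that $G(\Sigma_{g,r})$ has (T) for all $g\ge g_1$ and $r\ge1$.*

Fix finite generating sets for the groups $G(S)$ with $\chi(S)\ge-14$. For an affine action of $G(\Sigma)$, let $\nu(A)$ be the maximum of $|A|_{G(S)}$ over all embeddings of these surfaces in $\Sigma$. There are finitely many orbits of embeddings, so the maximum exists.

**Lemma 5.2.** *If the genus is large and $Z$ acts trivially, then*
$$\inf_{\hat x\in\hat A}\max_i\|\sigma_i\hat x-\hat x\|\le C\sqrt N\,\nu(A).$$

*Proof.* Take $\nu>\nu(A)$ and a lantern $R$. Let $H_0<G(R)$ consist of the elements that lift, fixing the boundary, to every threefold cover of $R$. It is normal of fixed finite index.

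For each cover $\pi$, join the components of $\pi^{-1}(R)$ by bands and add a summand of genus $3$. This gives a subsurface $S$ with $\chi(S)\ge-14$, and only finitely many configurations occur. Choose $\hat x(\pi)$ to be moved by at most $\nu$ by the generators of $G(S)$. Then any fixed element of $H_0$ moves $\hat x$ by $O(\nu)$.

A curve in $\pi^{-1}(R)$ borders a component of genus at least $3$ in $S$. Its twist is therefore a product of commutators in its centralizer. A fixed power of a twist in $R$ lifts to a product of commuting twists of this kind. By Lemma 2.2 it has $q=O(\nu)$ at $\hat x$.

Average the translates of $\hat x$ by coset representatives of $H_0$. At this point all seven twists have $q=O(\nu)$, by the properties of $q$ in Section 2.2. Now apply Proposition 3.1. ∎

**Lemma 5.3.** *Fix a surface $T$ and a finite set $\Phi\subset G(T\natural\Sigma_{1,1})$. There is $a$ such that the following holds for large $L$. Let $G(T\natural\Sigma_{200L,1})$ act on $A$, with $Z$ acting trivially and $\nu(A)\le1$. Then some $x\in A$ satisfies*
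$$\|\phi_jx-x\|\le L^a\qquad(\phi\in\Phi,\ j\le L),$$
*where $\phi_j$ is the copy of $\phi$ supported on $T$ and the $j$th handle.*

*Proof.* Let $T=\Sigma_{h,r}$, with the handles attached to its last boundary component. Consider colorings that begin with the first $r-1$ marked points on fixed sheets, followed by $(23)$ and $2h+1$ copies of $(12)$. The cover of a disc about this initial segment is $T$, with those $r-1$ boundary components capped.

Divide the remaining points into consecutive quadruples. Require at least $L$ of them to be colored entirely by $(12)$. In a random coloring, all but the last two transpositions are independent and uniform, up to an exponentially small error. Since $N\ge400L$, our colorings form a proportion at least $cN^{-r}$.

The first three points of each such quadruple give a handle, which we join to $T$ through the lower half plane. Up to a homeomorphism, these are the first $L$ handles. The cover of a disc joining the initial segment to one quadruple has connected boundary. By [MM], each $\phi_j$ is therefore the lift of a fixed braid in that disc, which has length $O(N)$ in the $\sigma_i$.

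There are $O(N)$ such braids in all. For $\hat x$ given by Lemma 5.2, the sum of their squared displacements is $O(N^4)$. So at some cover $\pi$ with one of our colorings this sum is $O(N^{4+r})$. Take $x=\hat x(\pi)$. ∎

*Proof of Theorem 5.1.* We show that $|A|_{G(\Sigma)}=0$. The vectors $b(s)$ of Section 2.2 are fixed by $Z$, so we may divide $A$ by $(V^Z)^\perp$. Then $Z$ acts trivially, since $G(\Sigma)$ is perfect. If $\nu(A)=0$, Lemma 5.2 and transitivity on $\mathcal H$ give the result.

Otherwise rescale so that $\nu(A)=|A|_{G(S)}=1$ for some $S$. A boundary interval $\iota$ of $S$ faces a complementary component of large genus. We first make choices that depend only on $(S,\iota)$.

A *spine* is a system of arcs with ends on $\iota$ such that $S$ is a regular neighborhood of its union with $\iota$. Any two spines are related by handle slides, by the connectivity of the flip graph [Ha]. Fix a spine $\mathcal A_0$. For each generator $s$ of $G(S)$, choose spines $\mathcal A_0,\dots,\mathcal A_e=s\mathcal A_0$ with consecutive ones disjoint. Inserting parallel copies, we arrange that the first and last have the same endpoints and that all other endpoints are distinct.

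Complete these arcs to lassos using disjoint arcs outside $S$, with the same completions for $\mathcal A_0$ and $\mathcal A_e$. Do this in a fixed surface $T=S\natural\Sigma_{h,1}$, so that the outside arcs have connected complement of large genus. Each spine now gives a dual system for its cocores. Let $\Pi_i$ be the product of its averaging operators. Consecutive $\Pi_i$ commute, and $\Pi_e=s\Pi_0s^{-1}$.

We need a fixed number $R$ of reservoirs, including spare ones for Corollary 4.2. Put $L=RM$. The handle slides are copies of finitely many elements of $G(T\natural\Sigma_{1,1})$. Write those elements as products of commutators. Let $\Phi$ contain the entries of the commutators and the generators of $G(S)$. The exponent $a$ of Lemma 5.3 is now fixed, independently of $t$ and $m$.

For large $g$, the surface $\Sigma'=T\natural\Sigma_{200L,1}$ embeds in $\Sigma$, extending $S$. Restrict the action to $G(\Sigma')$ and make its boundary twists trivial as before. This preserves $|A|_{G(S)}$ and does not increase $\nu$. Let $x$ be given by Lemma 5.3.

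The vector $v=b(s)$ for $G(S)$ is fixed by $G(\Sigma'\setminus S)$, which is the stabilizer of the cocores of every spine. So Corollary 4.2 applies to $z=\Pi_iv$, with $T$ enlarged by any one handle from a reservoir of a neighboring spine. By (1) and the commutator expressions, each slide for that neighboring spine has $|\chi|\le CL^aD$. A product of at most $L$ slides has $|\chi|\le CL^{a+2}D$. Adding commutator expressions for the generators of $G(S)$ to $\Phi$ at the outset gives the same bound for $\chi(s)$.

Write $\Pi^*$ for the average of the inverse elements. Since consecutive operators commute,
$$\langle\Pi_{i+1}^*x-\Pi_i^*x,v\rangle=\langle x-\Pi_i^*x,\Pi_{i+1}v\rangle+\langle\Pi_{i+1}^*x-x,\Pi_iv\rangle.$$
Also $\langle s\Pi_0^*x-\Pi_e^*x,v\rangle=\langle sx-x,\Pi_ev\rangle$. Every term on the right is $O(L^{a+2}D)$. For $x'=\Pi_0^*x$, summation gives
$$1=\sum_s\langle sx'-x',b(s)\rangle\le C(Rtm)^{a+2}\,2^{t+1}t!\,m^{-t/2}.$$
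Choose $t>2a+4$ and then $m$ large to get a contradiction. There are finitely many types $(S,\iota)$, so one lower bound on $g$ suffices. ∎

## 6 Near independence

*Proof of Theorem 1.6.* Suppose projections $P_{ij}$ decrease in both indices. Inserting intermediate projections gives
$$\|P_{a0}P_{0b}-P_{ab}\|\le\sum_{i<a,\ j<b}\|P_{i+1,j}P_{i,j+1}-P_{i+1,j+1}\|.$$
This reduces part 1 to single arcs. It also deduces part 2 from part 1: attach $Y'$ and $Y''$ one handle or boundary component at a time, and use $\sum_{i,j\ge0}(g+i+j)^{-3}=O(1/g)$.

So let $a,b$ be single arcs. A unit vector $y$ fixed by $G(Y\setminus b)$ gives an equivariant family $(y_\beta)$. Take $t=18$ and $m=\lfloor\theta g\rfloor$, with $\theta>0$ small and fixed. Then $D=O(g^{-9})$.

Fix a large constant $K$. For $\pi\in\mathcal H$, make the cuts in $\{1,\dots,N\}$ that isolate the first $K$ points and the images of marked points, and that divide the set into thirds. Call a frame *admissible* if it uses these cuts and at most $20$ others, and has connected preimage. Two further cuts suffice to make the preimage connected.

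The preimage is a subsurface $T\supset\partial Y$ of bounded complexity. For large $K$ it has room for dual systems, and $G(T)$ has (T). For small $\theta$, at least three complementary components of $T$ contain reservoirs.

Let $\mathcal V(T)$ be the set of all vectors $\Pi_\gamma y_\beta$ obtained from an arc and a dual lasso in $T$, with any reservoir. By Corollary 4.2, each $G(T)$-orbit in $\mathcal V(T)$ has diameter $O(D)$. Any two reservoirs can be compared with one in a third component. So $\mathcal V(T)$ has diameter $O(D)$. If one cut is added to the frame, some reservoir survives, and the two sets $\mathcal V$ intersect.

We claim that all these vectors lie within $O(N^6D)$ of $V^{G(Y)}$. On $(V^Z)^\perp$ they have norm $O(D)$, since $Z\subset G(T)$. So assume that $Z$ acts trivially. Choose, equivariantly in $\pi$, an admissible frame with at most two further cuts and a vector $\hat x(\pi)\in\mathcal V(T)$.

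Let $\phi$ be one of the mapping classes in Proposition 3.3. The frames chosen for $\pi$ and $\phi\pi$ have a common admissible refinement containing the support of $\phi$. This refinement has the same preimage under both covers. Thus $\|\phi\hat x-\hat x\|=O(D)$. By Proposition 3.3, some $\hat x(\pi)$ is within $O(N^6D)$ of $V^{G(Y)}$. All our vectors are translates of this one, so the claim follows.

Finally, choose a lasso for $b$, together with its reservoir, disjoint from $a$. Then $P_{Y\setminus a}y=P_{Y\setminus a}\Pi_\gamma y$ and $P_Y\Pi_\gamma y=P_Yy$. Hence
$$\|P_{Y\setminus a}y-P_Yy\|=O(N^6D)=O(g^{-3}).\qquad∎$$

## 7 Vanishing of $H^*(\operatorname{PMod}^n_{g,r};V)$

### 7.1 The ingredients for the proof of the main theorem

Let $k\ge2$. We compute cohomology with fixed free resolutions of finite type, so cochains form Hilbert spaces.

**(i) Ultraproducts.** The following argument is due to Bader–Sauer [BS].

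**Lemma 7.1.** *Let $H<G$ both have type $F_\infty$ and property $(T_{k-1})$.*

1. *The coboundaries of degree $k$ are closed, and have primitives bounded uniformly in $V$. Hence $H^k(G;V)$ is the Hilbert space of harmonic cocycles, and it commutes with ultraproducts.*
2. *If $H^k(G;V)\to H^k(H;V)$ is injective for all $V$, then it is bounded below uniformly in $V$.*
3. *A class restricted from $G$ to $H$ is fixed by the projection onto the invariants of any subgroup centralizing $H$.*

*Proof.* For 1 we may assume $V^G=0$. If the bound fails, there are unit $(k-1)$-cochains orthogonal to the cocycles whose coboundaries tend to zero. Their ultralimit is a nonzero harmonic cocycle. The ultraproduct has no invariants by (T), so this contradicts $(T_{k-1})$.

For 2, take the ultraproduct of unit classes whose restrictions tend to zero. For 3, the centralizer fixes the restricted class and preserves harmonicity, so it fixes the harmonic representative. ∎

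**(ii) An approximate contraction.** Let $G$ act on a semi-simplicial set $W$, transitively on the $p$-simplices for each $p\le k+1$. Let $P_I$ project onto the invariants of the stabilizer $G_I$, including $I=\emptyset$. Let $R_I$ be an equivariant family of orthogonal projections with $R_I\le R_{d_iI}$. The spaces $R_IV$, with projections as structure maps, form a coefficient system $RV$.

**Lemma 7.2.** *Suppose that these stabilizers have $(T_{k-1})$, and that restriction from $G$ to them is an isomorphism on complex cohomology below degree $k$. Suppose that, for all simplices $(a,I)$ of dimension at most $k+1$,*
$$\|P_IP_{(a,d_iI)}-P_{d_iI}\|\le\varepsilon,\qquad\|P_IR_{(a,I)}-P_IR_I\|\le\varepsilon,\tag{3}$$
*where $\varepsilon<1/(2k+3)$. Then $H^k_G(W;RV)\to H^k(G_a;R_aV)$ is injective for a vertex $a$.*

*Proof.* For $q<k$, the $q$th row of the equivariant spectral sequence is $H^q(G;\mathbb C)$ tensored with the complex of equivariant functions $c(I)\in P_IR_IV$. Define $(\mathsf hc)(I)=P_Ic(a,I)$. Transitivity makes this independent of $a$, and it takes values in the required space because $P_I$ commutes with $R_I$. We have
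$$(\mathsf h\delta+\delta\mathsf h)c(I)=P_IR_{(a,I)}c(I)+\sum_i(-1)^i\big(R_IP_{d_iI}-P_IR_{(a,I)}\big)c(a,d_iI).$$
By (3), this operator is within $(2k+3)\varepsilon$ of the identity in degrees $1,\dots,k$. So the rows are exact in those degrees, and the edge map is injective. ∎

**(iii) Restriction to a subsurface.** Assume $(T_{k-1})$ for surfaces of large genus with any fixed number of boundary components. Apply Lemma 7.2 to $O(Y)$ with $R_I=1$. Theorem 1.6 gives (3), and $O(Y)$ is highly connected. So cutting a nonseparating arc is injective on $H^k(-;V)$ when the genus is large compared with $k$ and the number of boundary components.

Consequently there is $h$ such that, for $S=\Sigma_{h,1}$, restriction from $G(\Sigma_{g,r})$ to $G(S)$ is injective on $H^k(-;V)$ for all $V$, whenever $g$ is large compared with $k$ and $r$.

### 7.2 The proof of the main theorem

**Theorem 1.1.** *For all $k,r,n\ge0$, the group $\operatorname{PMod}^n_{g,r}$ has $(T_k)$ for large $g$.*

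*Proof.* First take $n=0$ and $r\ge1$. We induct on $k$, for all $r$ at once, starting from Theorem 5.1. Choose $S=\Sigma_{h,1}$ as in (iii). Then choose $m\ge6h$ large, and finally $\Sigma=\Sigma_{L,1}\supset S$ with $L$ much larger than $m$. Put $G=G(\Sigma)$ and $H=G(S)$.

**Step 1: a limit class.** Suppose that for infinitely many $g$ there are representations $V_g$ of $G(\Sigma_{g,r})$ without invariants and nonzero classes $\alpha_g\in H^k(G(\Sigma_{g,r});V_g)$. Write $\Sigma_{g,r}=X\natural\Sigma$, so that only $X$ varies with $g$. Normalize $\alpha_g|_H$ to have norm one. By Lemma 7.1, the classes $\alpha_g|_G$ are bounded. They define a class $\alpha\in H^k(G;V)$ in the ultraproduct, with $\alpha|_H\ne0$.

For a subsurface $Y$ containing $X$, we now write $P_Y$ for the ultralimit of the corresponding projections. Suppose that $Y_1,Y_2$ are obtained from a connected surface $Y_0\supset X$ by attaching a fixed number of disjoint $1$-handles. Theorem 1.6 gives the exact identity
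$$P_{Y_1}P_{Y_2}=P_{Y_1\cup_{Y_0}Y_2}.\tag{4}$$
If this union is $\Sigma_{g,r}$ minus some discs, the right side is zero.

Let $\mathsf P$ be the projection for the complement of $S$, and let $V_S$ be its image. Lemma 7.1 gives $\mathsf P\alpha|_H=\alpha|_H$. We will show that $\mathsf P\alpha|_H=0$.

**Step 2: the support of the class.** A *block* is an embedding of $\Sigma_{m,1}$ in $\Sigma$ that meets $\partial\Sigma$ in a fixed boundary interval, sent into $J=X\cap\Sigma$. Let $W$ be the semi-simplicial set of isotopy classes of tuples $I=(B_0,\dots,B_p)$ of disjoint blocks, in order along $J$. The stabilizer of $I$ is $G(A_I)$, where $A_I$ is the complement of the blocks in $\Sigma$.

Let $Y_I$ be obtained by gluing $X$ to $A_I$ only along the part of $J$ preceding the blocks. Put
$$E_B=P_{X\cup B},\qquad N_I=P_{Y_I},\qquad R_I=(1-N_I)\prod_{B\in I}(1-E_B).$$
By (4), the factors of $R_I$ commute and $E_BN_{(B,I)}=N_I$. Also $N_{d_iI}\le N_I\le P_I$, and $P_I$ commutes with $E_B$ for $B\in I$.

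Apply Theorem 1.6(2) with overlap $A_{(B,I)}$, then with overlap $B$, and again with overlap $A_{(B,I)}$. Up to errors $O(1/m)$, this gives
$$P_IP_{(B,d_iI)}\approx P_{d_iI},\qquad P_IE_B\approx N_I,\qquad P_IN_{(B,I)}\approx N_I.\tag{5}$$
It follows that $P_I(1-E_B)(1-N_{(B,I)})\approx P_I(1-N_I)$. So (3) holds when $m$ is large.

At a vertex $B$, the group $G(X\cup B)$ centralizes $G(A_B)$. By Lemma 7.1, $(1-E_B)\alpha$ vanishes on $G(A_B)$. Lemma 7.2 now shows that $\alpha$ maps to zero in $H^k_G(W;RV)$. Hence its pullback to $W$ lifts to the coefficient system
$$\mathcal K(I)=\ker R_I=N_IV+\sum_{B\in I}E_BV.\tag{6}$$

**Step 3: transverse embeddings.** Let $\mathcal E$ be the set of isotopy classes of orientation-preserving embeddings of $S$ in the interior of $\Sigma$, with base point the inclusion $e_0$. The group $G\times H$ acts on it. For $e=\phi e_0$, define $\rho_e=\mathsf P\phi^{-1}\colon V\to V_S$. These maps are well defined and equivariant, with $G$ acting trivially on the target. We obtain a class
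$$\rho(\alpha)\in H^k_{G\times H}(\mathcal E;V_S).$$
On the diagonal copy of $H$ fixing $e_0$, it restricts to $\mathsf P\alpha|_H$.

Let $\mathbb A$ be the order complex of the poset of arc systems in $S$ that are based at a boundary point and cut $S$ into discs. It is contractible [H2, Ha]. Each system has at most $6h$ arcs. The order of their ends along the boundary orients and numbers the arcs $H$-equivariantly. Fix $6h$ disjoint parametrized strips across the model block, with connected complement and with ends away from its attaching interval.

For a simplex $y=(\mathcal A_0<\dots<\mathcal A_p)$ of $\mathbb A$, realize the systems disjointly, ordering parallel copies by their indices. Let $\mathcal Y_y$ be the set of simultaneous isotopy classes of configurations $(e,B_0,\dots,B_p)$ such that:

- $e(S)\cap B_i$ consists of the first $|\mathcal A_i|$ strips, identified in order with neighborhoods of the arcs of $\mathcal A_i$;
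- the surface $C_y=A_I\setminus e(S)$ is connected.

Change of coordinates gives $\mathcal Y_y=G/G(C_y)$. Forgetting a block preserves both conditions. So these sets form a semi-simplicial set $\mathcal Y$, with equivariant maps to $W$ and to $\mathbb A\times\mathcal E$.

For large $L$, Harer stability applies to all the inclusions $C_y\subset\Sigma\setminus e(S)$. Since $\mathbb A$ is contractible, the map
$$H^k_{G\times H}(\mathcal E;V_S)\longrightarrow H^k_{G\times H}(\mathcal Y;V_S)$$
is an isomorphism.

On $\mathcal Y$ we have $\rho_e\mathcal K(I)=0$. To see this, apply (4) with $Y_1$ the complement of $e(S)$.

- For $Y_2=X\cup B_i$, the overlap is $X\cup B_i$ minus the strips, which is connected. The union omits only the discs into which $\mathcal A_i$ cuts $S$. Thus $\rho_eE_{B_i}=0$.
- For $Y_2=Y_I$, the overlap is $X\natural C_y$. The union omits only the strips, which are discs. Thus $\rho_eN_I=0$.

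In both cases, every piece added to the overlap is attached along intervals and has free boundary. It is therefore a union of $1$-handles, as (4) requires.

By (6), $\rho(\alpha)$ vanishes on $\mathcal Y$, and hence on $\mathcal E$. This contradicts $\mathsf P\alpha|_H\ne0$ and completes the induction.

**Step 4: punctured and closed surfaces.** If $r+n>0$, then $\operatorname{PMod}^n_{g,r}$ is the quotient of $G(\Sigma_{g,r+n})$ by a central $\mathbb Z^n$. In the Hochschild–Serre spectral sequence, the lowest nonzero group $H^i(\operatorname{PMod}^n_{g,r};V)$ survives. So $(T_k)$ passes to the quotient. Finally, $H^*(\operatorname{Mod}_g;V)$ injects into $H^*(\operatorname{Mod}_g^1;V)$ by the Becker–Gottlieb transfer. ∎

### 7.3 Consequences

*Proof of Corollary 1.2.* Let $G=\pi_1X$. The $\ell^2$-cochains of a cover are the cochains of $X$ with coefficients in $\ell^2(G/\Gamma)$. Take the Hilbert sum, over all $\Gamma$, of the orthogonal complements of the invariants. By $(T_k)$ and Lemma 7.1 in degree $k+1$, its Laplacian is invertible in degrees at most $k$. The invariants contribute the cochain complex of $X$ for finite covers and nothing otherwise. ∎

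*Proof of Corollary 1.3.* We use the approach of [BLSW]. Let $\tilde G$ be the universal central extension of $\operatorname{Mod}_g$, with kernel $\langle z\rangle\cong\mathbb Z$. It has (T), being a perfect central extension of a Kazhdan group [BHV]. By Lemma 7.1, $H^2(\tilde G;V)=H^2(\tilde G;V^z)$ for every unitary $V$. This group vanishes by the Gysin sequence and $(T_2)$. So $\tilde G$ is Frobenius stable by [DGLT, Theorem 1.2].

An asymptotic representation of $\operatorname{Mod}_g$ is therefore close to representations $\rho_j$ of $\tilde G$ with $\|\rho_j(z)-1\|\to0$. The preimages of the mapping class groups of two disjoint large subsurfaces are commuting perfect groups containing $z$. Consider an eigenvalue $\lambda\ne1$ of $\rho_j(z)$. Its eigenspace contains a tensor product of irreducible representations of these two groups. Taking determinants shows that $\lambda$ has finite order $q$ and that both factors have dimension divisible by $q$. Hence $\|\rho_j(z)-1\|\ge q|\lambda-1|\ge4$. So eventually $\rho_j(z)=1$. ∎

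*Proof of Corollary 1.4.* The group $\Gamma$ has type $FP_\infty$. Thus [JR, Theorem 1.7] and the spectral sequence argument of [JR, Section 5.2] apply to the Birman sequence over $\Gamma$. They show that $H^i(\Gamma^n;\mathbb Q)$ is representation stable for $n\ge n_0=2i^2+6i$. In particular, it is spanned by permutations of classes pulled back from $\Gamma^{n_0}$.

For $n\le n_0$ and large $g$, Theorem 1.1 and Shapiro's lemma give the isomorphism. Surjectivity for all $n$ follows, and injectivity holds by transfer. ∎

## 8 Automorphism groups of free groups

We follow Section 7, with free products in place of boundary connected sums. Given a decomposition $F=A*B$, let $G(A)$ be the group of automorphisms that preserve $A$ and fix $B$ pointwise. We use these facts.

- The group $\operatorname{Aut}(F_n)$ has type $F_\infty$, and the poset of marked based graphs of rank $n$ is contractible [CV, HV1].
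- For large $n$, its Kazhdan constant for the Nielsen generators is at least $c/\sqrt n$ [KKN].
- The groups $\Gamma_{n,s}=F_n^{s-1}\rtimes\operatorname{Aut}(F_n)$ are rationally acyclic in a range tending to infinity with $n$ [HV2, Gal].
- The semi-simplicial set of ordered partial bases with a chosen complement is $\frac{n-3}2$-connected [RW, Section 5].
- The pointwise stabilizer of $S$ in $\operatorname{Aut}(S*C)$ is generated by $G(C)$ and the maps $z\mapsto zw$, for $z$ a basis letter of $C$ and $w\in S$ [Wa].

### 8.1 Independence

**Lemma 8.1.** *If $F_n=X*A*B$ with $A,B$ of bounded rank, then $\|P_{X*A}P_{X*B}-P_{F_n}\|=O(n^{-1/2})$.*

*Proof.* Average a unit vector fixed by $G(X*B)$ over all permutations of the letters of $X*A$. This changes neither its image under $P_{X*A}$ nor its image under $P_{F_n}$. A Nielsen generator fixes all but a proportion $O(1/n)$ of the terms. Now use the Kazhdan constant. ∎

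Induct on $k$, and suppose that $(T_k)$ fails for infinitely many $n$. Lemmas 7.2 and 8.1 give injectivity of restriction to $H=\operatorname{Aut}(S)$, for some $S=F_h$. Write $F_n=X*\Sigma$, with $\Sigma=S*C$ of large fixed rank $L$. As in Step 1 of Section 7.2, we obtain an ultraproduct $V$ and a class $\alpha$ on $G=\operatorname{Aut}(\Sigma)$ with $\mathsf P\alpha|_H\ne0$, where $\mathsf P=P_{X*C}$. Lemma 8.1 becomes an exact identity in $V$.

Let $V_S^\circ\subset V_S=\mathsf PV$ consist of the vectors fixed by all $z\mapsto zw$, with $z$ a letter of $X*C$ and $w\in S$. A translate of such a vector depends only on the split injection $e$ of $S$, and not on a complement. We denote it by $v_e$.

**Lemma 8.2.** *Let $F=S*C=A*B$ be any free factor of $\Sigma$ with a chosen complement. Define $\mathsf P$ and $V_S^\circ$ within $X*F$. Let $u\in P_{X*B}V$, and let $w_1,\dots,w_h$ be a basis of $S$.*

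1. *If $B$ contains elements $c_jw_j$ with $c_j\in C$, for all $j$, then $\mathsf Pu\in V_S^\circ$.*
2. *Suppose that, in bases of $A$ and $B$, each $w_j$ contains exactly once a letter $b_j$ of $B$ that occurs in no other $w_i$. If $P_{X*F}u=0$, then $u\perp V_S^\circ$.*

*Proof.* For 1, take a letter $z$ of $X$ and let $\phi$ be $z\mapsto zw_j$. The map $z\mapsto zc_jw_j$ fixes $u$ and lies in $G(X*C)\phi$. So $\mathsf Pu=\mathsf P\phi u$.

Let $\mathsf P'$ be the projection for the letters of $X*C$ other than $z$. It commutes with $\phi$. Lemma 8.1 gives $\mathsf P'u=\mathsf Pu$, since $u$ is fixed by $G(X)$. Therefore $\mathsf Pu=\mathsf P\phi\mathsf Pu$. Equality of norms forces $\phi\mathsf Pu=\mathsf Pu$. Conjugating by $G(X*C)$ gives the same for the other letters.

For 2, exchange the letters $b_j$ with disjoint sets of letters of $X$. This gives injections $e_1,\dots,e_q$ of $S$ such that all the $e_i(w_j)$ form part of one basis. For $v\in V_S^\circ$, Lemma 8.1 shows that the vectors $(1-P_{X*F})v_{e_i}$ are orthogonal. Each has inner product $\langle u,v\rangle$ with $u$. Since $q$ is arbitrary, Bessel's inequality gives $\langle u,v\rangle=0$. ∎

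Let $W$ now consist of decompositions $\Sigma=B_0*\dots*B_p*A_I$, with each block $B_i$ parametrized by $F_m$. Put $E_B=P_{X*B}$ and $N_I=P_{X*A_I}$, and define $R_I$ as before.

**Lemma 8.3.** *If $m$ is large and $L$ is much larger, the errors in (5) are arbitrarily small. Hence $\alpha$ lifts to the system $\mathcal K$ of (6).*

*Proof.* The first estimate is Lemma 8.1. For the third, a vector in $(N_{(B,I)}-N_I)V$ has about $L/m$ mutually orthogonal translates under $G(A_I)$.

For the second, let $u$ be a unit vector fixed by $G(A_I)$ and $G(X)$. The commuting projections $E_a=P_{X*\langle a\rangle}$, for the letters $a$ of $A_I$, give the Hoeffding decomposition $u=\sum_Ju_J$. Here $E_au_J=0$ for $a\in J$, and $E_au_J=u_J$ otherwise. The number $\mu_d=\|u_J\|^2$ depends only on $d=|J|$, and $u_\emptyset=N_Iu$.

We claim that $\mu_d\le\mu_{d+1}$ for $d\ge1$. Fix letters $a,b$ and a set $J$ of $d-1$ other letters. The automorphism $\omega\colon a\mapsto b\mapsto(ab)^{-1}$ has order three and fixes $u_{Ja}+u_{Jb}+u_{Jab}$. Apply both parts of Lemma 8.2 to $u_{Ja}$ and the decompositions
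$$\langle ab\rangle*\langle a\rangle=\langle a\rangle*\langle b\rangle.$$
They show that $u_{Ja}\perp\omega^{-1}u_{Ja}$. So the three translates of $u_{Ja}$ are orthogonal. Bessel's inequality gives $3\mu_d\le2\mu_d+\mu_{d+1}$, which proves the claim.

It follows that the nonempty sets $J$ containing at most a quarter of the letters carry total mass $o(1)$ as $L\to\infty$. A uniformly chosen set of any larger size misses $B$ with probability at most $(3/4)^m$. Thus $\|(E_B-N_I)u\|^2\le(3/4)^m+o(1)$. ∎

### 8.2 The proof of Theorem 1.5

**Step 1: the class takes values in $V_S^\circ$.** Let $\mathcal E$ be the set of split injections $S\to\Sigma$ with a chosen complement. In place of $\mathbb A$, use the $(k+1)$-skeleton of the contractible semi-simplicial set of tuples of bases of $S$.

Over a tuple $(\mathbf w_0,\dots,\mathbf w_p)$, take the decompositions $\Sigma=S*D_0*\dots*D_p*C'$, with $S$ and the $D_i\cong F_m$ parametrized. These map to $\mathcal E$. They also map to $W$, compatibly with faces: obtain $B_i$ by multiplying the first $h$ letters of $D_i$ on the right by the elements of $\mathbf w_i$, and take $A_I=S*C'$.

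By Lemma 8.2(1), $\rho_e\mathcal K(I)\subset V_S^\circ$. The stabilizers $\operatorname{Aut}(C')$ are rationally acyclic in our range. Step 3 of Section 7.2, with coefficients $V_S/V_S^\circ$, shows that $\alpha|_H$ lies in $H^k(H;V_S^\circ)$.

From now on, let $\rho_e$ denote translation followed by projection onto $V_S^\circ$. It depends only on the split injection $e$.

**Step 2: a contractible category of attaching points.** Let $\mathcal R$ be the following category. An object is a connected groupoid $\mathbf S$ on a finite pointed set $J$, with its vertex group at the base point identified with $S$. Morphisms are pointed functors that are surjective on objects and induce the identity on $S$. The group $H$ acts on $\mathcal R$.

The category is connected, since every object maps to one with a single point. Gluing groupoids along $S$ makes $|\mathcal R|$ an $H$-space. The natural fold map gives $x+x=x$ in its homotopy groups, so $\mathcal R$ is contractible. This is the usual argument for the Ran space [BD]. Let $\mathcal R_s$ be the full subcategory with $|J|\le s$.

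For $\mathbf S\in\mathcal R_s$, consider a connected free groupoid $\mathbf C$ on $J$, together with an identification of the vertex group of $\mathbf S*_J\mathbf C$ with $\Sigma$. The isomorphism classes of such data form a transitive $G$-set $\mathcal O(\mathbf S)$, with stabilizer $\Gamma_{L-h-|J|+1,|J|}$. A morphism of $\mathcal R_s$ acts by identifying objects of $\mathbf C$. It does not change the vertex group of the amalgam, or the split injection of $S$.

These stabilizers are rationally acyclic in our range when $L$ is large. So $\rho(\alpha)$ descends to a class
$$\beta\in H^k_H(\mathcal R_s;V_S^\circ).$$
On $\mathcal R_1$ it restricts to $\alpha|_H$.

**Step 3: transverse injections.** Let $\mathbb A$ be the $(k+1)$-skeleton of the semi-simplicial set of chains $y=(\Gamma_0\le\dots\le\Gamma_p)$ of marked based graphs of rank $h$, each with numbered half-edges. The full semi-simplicial set is contractible.

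Subdivide each half-edge of $\Gamma_p$ into one segment for every $i$ such that it survives in $\Gamma_i$, in order of $i$. Call the resulting graph $\Delta_y$ and its vertex set $J_y$. The face $d_i$ collapses the segments labeled $i$, which form a forest. Taking fundamental groupoids gives an $H$-equivariant map $|\mathbb A|\to|\mathcal R|$.

Join both ends of every segment to the base point by new edges, called tethers. The loops through the segments labeled $i$ generate a block $B_i$; add loops at the base point to bring its rank to $m\ge6h$. Attach a connected graph along $J_y$, and identify the fundamental group of the result with $\Sigma$. Let $\mathcal Y_y$ be the set of these data, with the attached graph taken up to homotopy equivalence relative to $J_y$. Let $A_I$ be the fundamental group of the attached graph together with the tethers.

For a face, collapse the forgotten segments and add their tethers and extra loops to the attached graph. This makes $\mathcal Y$ a semi-simplicial set mapping to $W$. Adding all tethers and extra loops gives compatible maps from $\mathcal Y_y$ to the sets $\mathcal O$. The stabilizers are again groups $\Gamma_{n,s}$ with $n$ large.

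Choose a maximal tree in the attached graph. Each segment $\sigma$ then contributes a word $t_\sigma^{-1}b_\sigma t'_\sigma$ to the injection $e$. Here $b_\sigma$ is a letter of its block, and $t_\sigma,t'_\sigma$ are letters of $A_I$ used by no other segment. For each $i$, the graph $\Delta_y$ has a maximal tree omitting only segments labeled $i$. The corresponding basis of $S$ satisfies Lemma 8.2(2) for both $B_i$ and $A_I$. Since $P_{X*\Sigma}=0$, we get $\rho_e\mathcal K(I)=0$. Therefore $\beta$ pulls back to zero on $\mathbb A$.

**Step 4: conclusion.** The finite $k$-skeleton of $BH$ lifts to the homotopy quotients of both $\mathbb A$ and $\mathcal R_1$. Since $\mathcal R$ is contractible, the two lifts are homotopic over $BH$ in the homotopy quotient of some $\mathcal R_s$. This $s$ depends only on $h$ and $k$, so it can be chosen before $L$.

One lift pulls $\beta$ back to zero, and the other pulls it back to $\alpha|_H$. Restriction to the $k$-skeleton is injective in degree $k$. So $\alpha|_H=0$, a contradiction.

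Thus $\operatorname{Aut}(F_n)$ has $(T_k)$ for large $n$. Galatius's theorem handles the invariant vectors. The Becker–Gottlieb transfer gives the result for $\operatorname{Out}(F_n)$, and Shapiro's lemma gives it for finite index subgroups. ∎

## References

[A] J. E. Andersen, *Mapping class groups do not have Kazhdan's property (T)*, arXiv:0706.2184.

[ALOV] N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant, *Log-concave polynomials II*, Ann. of Math. 199 (2024).

[BD] A. Beilinson, V. Drinfeld, *Chiral algebras*, AMS, 2004.

[BE] I. Berstein, A. Edmonds, *On the construction of branched coverings of low-dimensional manifolds*, Trans. AMS 247 (1979).

[BHV] B. Bekka, P. de la Harpe, A. Valette, *Kazhdan's property (T)*, Cambridge, 2008.

[BLSW] U. Bader, A. Lubotzky, R. Sauer, S. Weinberger, *Stability and instability of lattices in semisimple groups*, J. Anal. Math. 151 (2023).

[Bo] A. Borel, *Stable real cohomology of arithmetic groups*, Ann. Sci. ENS 7 (1974).

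[Br] M. Bridson, *Semisimple actions of mapping class groups on CAT(0) spaces*, in Geometry of Riemann surfaces, Cambridge, 2010.

[BS] U. Bader, R. Sauer, *Higher Kazhdan property and unitary cohomology of arithmetic groups*, arXiv:2308.06517.

[CF] T. Church, B. Farb, *Representation theory and homological stability*, Adv. Math. 245 (2013).

[CV] M. Culler, K. Vogtmann, *Moduli of graphs and automorphisms of free groups*, Invent. Math. 84 (1986).

[D] J.-P. Demailly, *Complex analytic and differential geometry*, Chapters III and VIII.

[DGLT] M. De Chiffre, L. Glebsky, A. Lubotzky, A. Thom, *Stability, cohomology vanishing, and nonapproximable groups*, Forum Math. Sigma 8 (2020).

[FM] B. Farb, D. Margalit, *A primer on mapping class groups*, Princeton, 2012.

[FMa] W. Fulton, R. MacPherson, *A compactification of configuration spaces*, Ann. of Math. 139 (1994).

[Gal] S. Galatius, *Stable homology of automorphism groups of free groups*, Ann. of Math. 173 (2011).

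[Gar] H. Garland, *p-adic curvature and the cohomology of discrete subgroups of p-adic groups*, Ann. of Math. 97 (1973).

[GK] R. Gohm, C. Köstler, *Noncommutative independence from the braid group $B_\infty$*, Comm. Math. Phys. 289 (2009).

[H1] J. Harer, *Stability of the homology of the mapping class groups of orientable surfaces*, Ann. of Math. 121 (1985).

[H2] J. Harer, *The virtual cohomological dimension of the mapping class group of an orientable surface*, Invent. Math. 84 (1986).

[Ha] A. Hatcher, *On triangulations of surfaces*, Topology Appl. 40 (1991).

[HV1] A. Hatcher, K. Vogtmann, *Cerf theory for graphs*, J. London Math. Soc. 58 (1998).

[HV2] A. Hatcher, K. Vogtmann, *Homology stability for outer automorphism groups of free groups*, Algebr. Geom. Topol. 4 (2004); erratum with N. Wahl, 6 (2006).

[JR] R. Jiménez Rolland, *Representation stability for the cohomology of the moduli space $\mathcal M_g^n$*, Algebr. Geom. Topol. 11 (2011).

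[KKN] M. Kaluba, D. Kielak, P. Nowak, *On property (T) for $\operatorname{Aut}(F_n)$ and $\operatorname{SL}_n(\mathbb Z)$*, Ann. of Math. 193 (2021).

[MM] J. Montesinos-Amilibia, H. Morton, *Fibred links from closed braids*, Proc. London Math. Soc. 62 (1991).

[N] P. Nowak, *Property (T) and nonlinearity of mapping class group quotients*, arXiv:2609.12196.

[P1] A. Putman, *The stable cohomology of the moduli space of curves with level structures*, arXiv:2209.06183.

[P2] A. Putman, *The rational homology of quotients of the curve complex*, arXiv:2610.10775.

[RW] O. Randal-Williams, N. Wahl, *Homological stability for automorphism groups*, Adv. Math. 318 (2017).

[S] Y. Shalom, *Rigidity of commensurators and irreducible lattices*, Invent. Math. 141 (2000).

[W] N. Wahl, *Homological stability for mapping class groups of surfaces*, in Handbook of moduli III, 2013.

[Wa] R. Wade, *Folding free-group automorphisms*, Q. J. Math. 65 (2014).
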